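\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbf G_{n,m}}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\Ha}{\mathcal H}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\gr}{graph}

\begin{document}

\title[Convex functions and branch points]{Convex functions of the Gauss map and branch points of stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

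\begin{abstract}
We prove a H\"older estimate for the Gauss map of a branched minimal submanifold of any multiplicity and codimension, assuming that its Gauss image supports a strictly convex function. As a consequence, a stable immersed minimal hypersurface whose singular set has locally finite codimension two measure is a multi-valued $C^{1,\alpha}$ graph wherever it is close to a hyperplane. In particular its tangent planes at branch points are unique. This extends a theorem of Wickramasekera from multiplicity two to every multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

Allard's theorem \cite{al} says that a minimal submanifold which is weakly close to a plane of multiplicity one is a $C^{1,\alpha}$ graph. A small catenoid shows that this fails for higher multiplicity. For stable hypersurfaces such necks are excluded by the curvature estimates of Schoen-Simon-Yau \cite{ssy} in dimension $n\le5$. In all dimensions, Schoen-Simon \cite{ss} proved that an embedded stable hypersurface with small singular set splits into smooth graphs near a hyperplane. Wickramasekera \cite{w2} later found the optimal hypothesis for this conclusion.

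Immersed hypersurfaces behave differently, since they may have branch points. There are stable minimal surfaces in $\R^3$ asymptotic at the origin to the $Q$-valued graph of $\mathrm{Re}\,z^{1+1/Q}$. Large families of branched examples in higher dimensions were constructed by Simon-Wickramasekera \cite{sw} and Krummel \cite{kr}.

We use the following terminology. Let $U\subset\R^{n+m}$ be open, $n\ge2$. A \emph{branched minimal submanifold} of $U$ is a smooth, proper, minimal immersion $X:M^n\to U\setminus S$ of an oriented manifold, where $S$ is closed in $U$ and has locally finite $\Ha^{n-2}$ measure, such that the associated varifold has locally finite mass and is stationary in $U$. No structure is assumed at the points of $S$, and $M$ need not be connected. When $m=1$ we call $M$ \emph{stable} if its second fundamental form $B$ satisfies
\begin{equation}\label{stab}
\int_M|B|^2\phi^2\le\int_M|\n\phi|^2
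\end{equation}
for every Lipschitz function $\phi$ with compact support in $M$. The basic regularity result for this class is due to Wickramasekera \cite{w1}.

\begin{thm}[\cite{w1}]\label{old}
If a stable branched minimal hypersurface of a ball is sufficiently close, as a varifold, to a hyperplane of multiplicity two, then in the interior it is the graph of a two-valued $C^{1,\alpha}$ function.
\end{thm}

For multiplicity $Q\ge3$ there are two partial results. Minter-Wickramasekera \cite{mw} obtained a structure theorem for stable varifolds without classical singularities of density less than $Q$. That hypothesis forbids a transverse crossing of two sheets. Bellettini \cite{be} treated the class above for every $Q$, and proved by De Giorgi iteration that the hypersurface is a multi-valued \emph{Lipschitz} graph. A Lipschitz bound does not prevent the approximating planes from rotating as the scale decreases. To our knowledge it has remained open whether Theorem \ref{old} holds for $Q\ge3$, and whether a tangent plane at a branch point is unique. We answer both questions affirmatively.

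The method comes from the Bernstein problem in higher codimension. Xin-Yang \cite{xy} used the height functions of the Pl\"ucker embedding to build convex functions on the Grassmannian manifold, and composed them with the harmonic Gauss map to obtain functions whose Laplacian dominates $|B|^2$. They combined these with Simons' inequality. Near a branch point $|B|$ is unbounded, so we combine them instead with a power $\tau^q$, $q<1$, of the tilt. This produces arbitrarily many bounded subharmonic functions with disjoint supports. If the Gauss image did not shrink from one scale to the next, each support would carry a definite amount of area, which is impossible.

In Section 2 we collect the facts we need on the Grassmannian manifold, on the singular set and on multi-valued functions.

In Section 3 we estimate the Laplacians of two functions of the Gauss map: the power $\tau^q$, and a concave function vanishing at an extreme point of the Gauss image.

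In Section 4 we build the disjointly supported subharmonic functions from them. We also construct a test function for the stability inequality.

In Section 5 we prove the H\"older estimate for the Gauss map in arbitrary codimension, and a tilt estimate for stable hypersurfaces. In Section 6 we deduce the following theorems. Here $D_r\subset\R^n$ and $B_r\subset\R^{n+m}$ denote open balls.

\begin{thm}\label{main1}
There is $\ep_0=\ep_0(n)>0$ with the following property. Let $M$ be a stable branched minimal hypersurface of $B_{10}(0)\subset\R^{n+1}$ with
$$E^2=\int_Mx_{n+1}^2\le\ep_0^2.$$
Then the varifold of $M$ in $D_1\times(-1,1)$ is the graph of a $Q$-valued $C^{1,\alpha}$ function $u$, for some integer $Q\ge0$, and
$$\|u\|_{C^{1,\alpha}(D_1)}\le CE.$$
The constants $\alpha\in(0,1)$ and $C$ depend only on $n$ and $Q$.
\end{thm}

\begin{thm}\label{main2}
Let $V$ be the varifold of a stable branched minimal hypersurface of $U\subset\R^{n+1}$, or a limit of such varifolds. Suppose that some tangent cone of $V$ at $x\in\spt V$ is invariant under translations along an $(n-2)$-dimensional subspace; for instance, it may be a hyperplane of any multiplicity. Then near $x$ the varifold $V$ is a finite sum of graphs of multi-valued $C^{1,\alpha}$ functions, for some $\alpha>0$. The tangent cone at $x$ is unique and is a sum of hyperplanes.

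This description holds at every point of $\spt V$ outside a relatively closed set of Hausdorff dimension at most $n-3$, which is empty if $n=2$.
\end{thm}

Section 6 also contains a $C^{1,\alpha}$ theorem and a Bernstein type theorem in arbitrary codimension.

Several ingredients have earlier sources. The subharmonicity of a power less than one of a harmonic gradient is due to Stein-Weiss \cite{stw}. Li-Wang \cite{lw} counted disjointly supported subharmonic functions in order to restrict the image of a harmonic map. Our tilt estimate, Theorem \ref{tilt}, is Bellettini's in the case of one hyperplane, and its proof follows his iteration. As far as we recall, recent preprints of Minter-Xiao (for $\Ha^{n-2}(S)=0$) and of G.~Wang and X.~Zhang (with branch points) contain sheeting theorems near non-planar cones, the latter in the Lipschitz category and with the bound $n-3$. We do not use them, and we claim no priority for Theorem \ref{tilt} or for that bound. The new points are the H\"older estimate of Theorem \ref{holder} and the $C^{1,\alpha}$ regularity and uniqueness which follow from it.

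\section{Preliminaries on $\G$ and on branched submanifolds}

We regard the Grassmannian manifold $\G$ of oriented $n$-planes in $\R^{n+m}$ as the set of unit simple vectors in $\Lambda^n\R^{n+m}$. The induced metric is the canonical metric $g$. Distances and diameters are always measured in $\Lambda^n\R^{n+m}$, so that
$$|P-P_0|^2=2-2w,\qquad w=\lan P,P_0\ran .$$
Let $\theta_1,\dots,\theta_n$ be the Jordan angles between $P$ and $P_0$, and let $\Pi_P$ be the orthogonal projection onto $P$. The tilt $\tau=\tau(P,P_0)\ge0$ is defined by
$$\tau^2=\sum_i\sin^2\theta_i=\tfrac12|\Pi_P-\Pi_{P_0}|^2.$$
It satisfies the triangle inequality. Since $|w|=\prod\cos\theta_i$, we have $\sin^2\theta_i\le1-w^2\le\tau^2$. Hence
\begin{equation}\label{compare}
\tau\le\sqrt n\,|P-P_0|,\qquad\text{and}\qquad |P-P_0|\le\sqrt2\,\tau\quad\text{if }w\ge0.
\end{equation}

The Gauss map $\gamma:M\to\G$ of a minimal immersion is harmonic \cite{rv}, and $|d\gamma|=|B|$. For a smooth function $F$ on $\G$ and an orthonormal frame $e_k$ of $M$, this gives
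\begin{equation}\label{comp}
\Delta(F\circ\gamma)=\sum_k\Hess F(\gamma_*e_k,\gamma_*e_k).
\end{equation}
We call a compact set $\K\subset\G$ \emph{admissible} if there is a smooth function $F$ on $\G$ such that every minimal immersion satisfies
\begin{equation}\label{adm}
\Delta(F\circ\gamma)\ge|B|^2\qquad\text{on }\gamma^{-1}(\K).
\end{equation}
By \eqref{comp}, $\K$ is admissible if some neighborhood of it carries a smooth function with positive definite Hessian.

The main example comes from the function $v=w^{-1}$ on $\{w>0\}$. Xin-Yang \cite[Proposition 3.1]{xy} proved that
$$\Hess v\ge v(2-v)g\qquad\text{where }v\le2.$$
Thus $\K_\beta=\{w\ge1/\beta\}$ is admissible for $1\le\beta<2$, and this suffices for Theorems \ref{main1} and \ref{main2}. Jost-Xin-Yang \cite[Theorem 3.1]{jxy2} showed that $\Delta(v\circ\gamma)\ge c(\beta)|B|^2$, with $c(\beta)>0$, wherever $v\circ\gamma\le\beta<3$. So $\K_\beta$ is in fact admissible for $\beta<3$.

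For a branched minimal submanifold we write $M\cap W$ for $X^{-1}(W)$. Components and volumes are taken in $M$. Functions on $U$ are regarded as functions on $M$ by composition with $X$. The following lemma is standard; compare \cite[Section 4.7]{eg} and \cite{ms}.

\begin{lem}\label{basic}
Let $M$ be a branched minimal submanifold of $U$.
\begin{enumerate}
\item For every compact $Y\subset U$ there are Lipschitz functions $\chi_j:U\to[0,1]$, each vanishing near $S\cap Y$, such that $\chi_j\to1$ on $U\setminus S$ and $\int_M|\n\chi_j|^2\to0$.
\item If $U'\subset U$ is open, any union of components of $M\cap U'$ is a branched minimal submanifold of $U'$.
\item If $u\ge0$ is bounded, locally Lipschitz and weakly subharmonic on $M$, and $B_r(X(p))\subset U$, then
$$\omega_nr^nu(p)\le\int_{M\cap B_r(X(p))}u,\qquad \omega_n=\Vol(D_1).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the monotonicity formula, $\Vol(M\cap B_r)\le Cr^n$ for small balls near $Y$. The set $S\cap Y$ can be covered by finitely many arbitrarily small balls with $\sum r_i^{n-2}\le C$. The maximum of the usual cut-off functions of these balls equals $1$ near $S\cap Y$, is supported in any prescribed neighborhood of $S\cap Y$, and has Dirichlet integral at most a fixed constant $C'$.

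Choose such functions $\zeta_1,\zeta_2,\dots$ with supports shrinking to $S\cap Y$, and with $\zeta_{l+1}$ supported in the interior of $\{\zeta_l=1\}$. Their gradients have disjoint supports. Hence $\chi_j=1-j^{-1}\sum_{l\le j}\zeta_l$ has Dirichlet integral at most $C'/j$.

(2) Only stationarity needs proof. For a smooth vector field $\xi$ with compact support in $U'$, apply the divergence theorem to $\chi_j\xi$ on the chosen components and let $j\to\infty$.

(3) Let $\phi\in C_c^\infty(U)$, $\phi\ge0$. Testing with $u\phi^2\chi_j^2$ gives
$$\int\phi^2\chi_j^2|\n u|^2\le4\int u^2|\n(\phi\chi_j)|^2,$$
so $\phi\n u\in L^2(M)$. Testing with $\phi\chi_j$ then gives
$$\int\chi_ju\,\Delta\phi\ge\int\phi\,\n u\cdot\n\chi_j-\int u\,\n\phi\cdot\n\chi_j\longrightarrow0 .$$
Thus $\int u\Delta\phi\ge0$. The usual radial choices of $\phi$ show that $r^{-n}\int_{M\cap B_r(X(p))}u$ is nondecreasing in $r$. Its limit at $r=0$ is at least $\omega_nu(p)$.
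\end{proof}

We describe multi-valued functions by their first order jets. A \emph{$Q$-valued $C^{1,\alpha}$ function of norm at most $L$} on $D_1$ assigns to each $x$ an unordered $Q$-tuple of pairs
$$(y_i,Z_i)\in\R^m\times\mathrm{Hom}(\R^n,\R^m),\qquad |y_i|+|Z_i|\le L,$$
in such a way that the tuples at any two points $x,x'$ can be numbered to satisfy
\begin{equation}\label{jet}
|Z_i'-Z_i|\le L|x'-x|^\alpha,\qquad|y_i'-y_i-Z_i(x'-x)|\le L|x'-x|^{1+\alpha}.
\end{equation}
Its graph is the varifold
$$\varphi\longmapsto\int_{D_1}\sum_i\varphi\big((x,y_i),\gr Z_i\big)\det(I+Z_i^TZ_i)^{1/2}\,dx .$$
By \eqref{jet}, the dilations of this varifold about a point $(x,y)$ converge to the sum of the planes $\gr Z_i$ over those $i$ with $y_i=y$. So the tangent cone at every point is unique. By the Arzel\`a-Ascoli theorem, a sequence of such functions with fixed $Q,\alpha,L$ has a subsequence whose jets converge uniformly. The limit again satisfies \eqref{jet}, and the graphs converge as varifolds.

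\section{Laplacian estimates of two functions of the Gauss map}

Fix $P_0\in\G$, and let $y^1,\dots,y^m$ be orthonormal linear coordinates on $P_0^\perp$. They are harmonic on any minimal submanifold, and $\tau=\tau(\gamma,P_0)$ satisfies $\tau^2=\sum_a|\n y^a|^2$. Put $|\n^2y|^2=\sum_a|\n^2y^a|^2$. The Gauss equation gives $\mathrm{Ric}\ge-|B|^2$. Where $\tau>0$, Bochner's formula therefore yields
$$\tau\Delta\tau+|\n\tau|^2\ge|\n^2y|^2-\tau^2|B|^2 .$$
A trace-free symmetric $n\times n$ matrix $T$ satisfies $|T\xi|^2\le\frac{n-1}n|T|^2|\xi|^2$. Applying this to $\tau\n\tau=\sum_a\n^2y^a(\n y^a)$ and using the Cauchy-Schwarz inequality, we get
$$|\n\tau|^2\le\frac{n-1}n|\n^2y|^2 .$$
From now on let
$$q=1-\frac1n .$$
Then $(2-q)\frac{n-1}n=1-n^{-2}$, and
$$\Delta\tau^q=q\tau^{q-2}\big(\tau\Delta\tau+|\n\tau|^2-(2-q)|\n\tau|^2\big).$$
We have proved the first estimate.

\begin{pro}\label{kato}
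At every point of a minimal submanifold where $\tau>0$,
$$\Delta\tau^q\ge\frac q{n^2}\tau^{q-2}|\n^2y|^2-q\tau^q|B|^2\ge-\tau^q|B|^2 .$$
\end{pro}

The second function is adapted to the Gauss image. Let $\K$ be admissible, and let $K\subset\K$ be compact with diameter $d>0$. The Hessian of $|\cdot-P_0|^2=2-2w$ equals $2g$ at $P_0$. By continuity and homogeneity there is $d_0=d_0(n,m)>0$ such that
\begin{equation}\label{hessw}
\tfrac74g\le\Hess|\cdot-P_0|^2\le\tfrac94g\qquad\text{where }|P-P_0|\le d_0 .
\end{equation}

Suppose first that $d\le d_0$. Choose $P_0,P_1\in K$ with $|P_0-P_1|=d$, and put
$$h(P)=2\big(d^2-|P-P_1|^2\big)+|P-P_0|^2 .$$
The first term is nonnegative on $K$ and vanishes at $P_0$. By \eqref{hessw}, $\Hess h\le-\frac54g$ on $K$. The Lipschitz constant of $h|_K$ is at most $6d$.

Suppose next that $d>d_0$. Take $F$ as in \eqref{adm}, let $P_0$ maximize $F$ on $K$, and put
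$$h(P)=a\big(F(P_0)-F(P)\big)+|P-P_0|^2 .$$
The Hessian of the last term is bounded on $\G$. So $\Delta(h\circ\gamma)\le-|B|^2$ on $\gamma^{-1}(K)$ for a suitable $a=a(n,m)$. The Lipschitz constant of $h$ is at most some $C(n,m,F)$, which is at most $Cd/d_0$. The two cases together give the following statement.

\begin{pro}\label{peak}
For each admissible $\K$ there is a constant $C_0$ with the following property. For every compact $K\subset\K$ of diameter $d>0$ there are $P_0\in K$ and a smooth function $h$ on $\G$ with $h(P_0)=0$ such that
$$h(P)\ge|P-P_0|^2,\qquad|h(P)-h(P')|\le C_0d\,|P-P'|\qquad(P,P'\in K),$$
and $\Delta(h\circ\gamma)\le-|B|^2$ on every minimal submanifold with Gauss image in $K$.
\end{pro}

\section{Construction of the test functions}

Keep the notation of Proposition \ref{peak}, and assume in addition that $K$ is \emph{connected}. On $K$ define
$$s=\frac{|P-P_0|}d,\qquad t=\frac{\tau(P,P_0)}d,\qquad H=\frac h{d^2}.$$
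We have $0\le s\le1$ and $d\le2$. By \eqref{compare} and Proposition \ref{peak},
\begin{equation}\label{sizes}
s^2\le H\le C_0s,\qquad t\le\sqrt n\,s,\qquad t\ge\tfrac12s\quad\text{if }s\le\tfrac12 .
\end{equation}
In particular $t^q\le\sqrt n$. For $k\ge4\sqrt n$ put
$$f_k=t^q-kH .$$
On a minimal submanifold with Gauss image in $K$, Propositions \ref{kato} and \ref{peak} give
\begin{equation}\label{sub}
\Delta(f_k\circ\gamma)\ge\Big(\frac k{d^2}-\sqrt n\Big)|B|^2\ge0\qquad\text{where }t\circ\gamma>0 .
\end{equation}

The set $K$ contains $P_0$ and a point with $s\ge\frac12$. As it is connected, $s$ takes every value in $[0,\frac12]$. By \eqref{sizes},
$$\lambda_k:=\max_Kf_k\ \ge\ b_k:=\max_{0\le\sigma\le1/2}\big((\sigma/2)^q-kC_0\sigma\big).$$
The number $b_k$ does not depend on $K$, and it is positive because $q<1$.

On the set $E_k=\{f_k\ge\lambda_k/2\}$ we have $t^q\ge b_k/2$ and $ks^2\le t^q\le\sqrt n$. Hence
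\begin{equation}\label{annulus}
n^{-1/2}(b_k/2)^{1/q}\le s\le n^{1/4}k^{-1/2}\qquad\text{on }E_k .
\end{equation}
The left side is positive, and the right side tends to zero as $k\to\infty$. So we can choose $4\sqrt n=k_1<k_2<\cdots$, depending only on $n$ and $C_0$, for which the intervals in \eqref{annulus} are pairwise disjoint. The functions
$$u_i=\Big(\frac{2f_{k_i}}{\lambda_{k_i}}-1\Big)_+$$
then have disjoint supports, and each has maximum $1$. Since $t>0$ on $E_{k_i}$, the function $u_i\circ\gamma$ is locally Lipschitz, and it is subharmonic by \eqref{sub}.

Finally, if $P,P'\in K$ and $|P-P'|\le\delta d$, then
$$|f_k(P)-f_k(P')|\le(\sqrt n\,\delta)^q+kC_0\delta .$$
Given $N$, choose $\delta$ so that the right side is at most $b_k/4$ for $k=k_1,\dots,k_N$. Then $u_i\ge\frac12$ within distance $\delta d$ of any maximum point of $u_i$. We record the result.

\begin{pro}\label{many}
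Let $\K$ be admissible and let $N$ be a positive integer. There is $\delta=\delta(n,m,\K,N)>0$ with the following property. For every compact connected $K\subset\K$ of diameter $d>0$ there are continuous functions $u_1,\dots,u_N:K\to[0,1]$ with disjoint supports, and points $P_1,\dots,P_N\in K$, such that
\begin{enumerate}
\item $u_i(P)\ge\frac12$ whenever $P\in K$ and $|P-P_i|\le\delta d$;
\item $u_i\circ\gamma$ is locally Lipschitz and subharmonic on every minimal submanifold with Gauss image in $K$.
\end{enumerate}
\end{pro}

We turn to the test function for the stability inequality. Let $m=1$, identify $\gamma$ with the unit normal $\nu:M\to S^n$, and put $L=\Delta+|B|^2$. Write $\nu=(\nu',\nu'')\in\R^3\times\R^{n-2}$ and $S^2=\{\nu''=0\}$.

\begin{pro}\label{psi}
Let $\N\subset S^2$ be finite and nonempty, with $\N=-\N$. There are a constant $c>0$ and a continuous function $\Psi\ge0$ on $S^n$, vanishing exactly on $\N$ and locally Lipschitz off $\N$, such that every minimal hypersurface satisfies
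\begin{equation}\label{Lpsi}
L(\Psi\circ\nu)\ge c|B|^2
\end{equation}
weakly on $\{\nu\notin\N\}$.
\end{pro}

\begin{proof}
We take the maximum of three subsolutions. Let $W_\rho$ be the union of the caps
$$\{\nu:\lan\nu,a\ran>0,\ \tau(\nu,a)<\rho\},\qquad a\in\N,$$
where $\tau(\nu,a)^2=1-\lan\nu,a\ran^2$. Note that $|\nu''|\le\tau(\nu,a)$. Fix $\rho_0\le\frac12$ so that the caps of $W_{\rho_0}$ have disjoint closures.

\emph{Step 1: a subsolution near $S^2$.} Let $l\ge2$ be the number of points of $\N$, and put $\psi_0=\prod_{a\in\N}(1-\lan\cdot,a\ran)^{1/l}$ on $S^2$. Off $\N$ we have $\Delta_{S^2}\log\psi_0=-1$, so
$$\Delta_{S^2}\psi_0+2\psi_0=\psi_0\big(1+|\n\log\psi_0|^2\big).$$
The right side is positive, and near $\N$ it is comparable to $\dist(\cdot,\N)^{2/l-2}$. It therefore has a positive lower bound. Subtract a small positive constant from $\psi_0$, and smooth the result near $\N$, where it is negative. This gives a smooth function $\psi$ on $S^2$ with
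$$\psi<0\ \text{ on }\N,\qquad\psi>0\ \text{ on }S^2\setminus W_{\rho_0},\qquad\Delta_{S^2}\psi+2\psi>0\ \text{ on }\{\psi\ge0\}.$$
For a constant $\mu>0$, define near $S^2$
$$\Psi_1(\nu)=|\nu'|\,\psi(\nu'/|\nu'|)+\mu|\nu''|^2 .$$

Let $A$ be the shape operator, a trace-free symmetric endomorphism of $\nu^\perp$. By \eqref{comp}, $L(\Psi_1\circ\nu)$ is the value at $A$ of the quadratic form
$$\mathcal Q_\nu(A)=\sum_k(\Hess\Psi_1+\Psi_1g)(Ae_k,Ae_k).$$
Let $\Pi''$ be the projection onto $\R^{n-2}$. For $\nu\in S^2$, let $T$ be $\Hess_{S^2}\psi+\psi g$ on $T_\nu S^2$, extended by zero. Then
$$\mathcal Q_\nu(A)=\tr(TA^2)+2\mu|\Pi''A|^2 .$$
If $\Pi''A=0$, then $A$ is a trace-free symmetric endomorphism of the plane $T_\nu S^2$. Its square is a multiple of the identity of that plane, so
$$\tr(TA^2)=\tfrac12(\Delta_{S^2}\psi+2\psi)|A|^2 .$$
By compactness we can fix $\mu$ so large that $\mathcal Q_\nu$ is positive definite for all $\nu\in S^2$ with $\psi(\nu)\ge0$. By continuity there are $\eta\in(0,\frac12)$ and $c_1>0$ such that $L(\Psi_1\circ\nu)\ge c_1|B|^2$ wherever $|\nu''|\le\eta$ and $\Psi_1\ge0$. We take the tube $\mathcal T=\{|\nu''|\le\eta\}$ as the domain of $\Psi_1$.

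\emph{Step 2: two more subsolutions.} Fix $b>0$ with $b\eta>\max_{\mathcal T}\Psi_1$. The function equal to $\max(\Psi_1,b|\nu''|)$ on $\mathcal T$ and to $b|\nu''|$ elsewhere is continuous, and it is positive on $\partial W_{\rho_0}$. Choose $\kappa>0$ so that $\kappa\rho_0^q$ is less than its minimum there. Since $q<1$, we can then choose $0<\rho<\min(\rho_0,\eta)$ with $2b\rho<\kappa\rho^q$. Define
$$\Psi_2=b|\nu''|+b\rho\quad\text{on }S^n\setminus W_\rho,\qquad\Psi_3=\kappa\,\tau(\cdot,a)^q\quad\text{on }\overline W_{\rho_0},$$
where $a$ is the center of the cap in question.

From $L\nu''=0$ we get $L|\nu''|\ge0$ weakly, so $L(\Psi_2\circ\nu)\ge b\rho|B|^2$. For a hypersurface, $|\n^2y|^2=(1-\tau^2)|B|^2$. So Proposition \ref{kato} gives $L(\Psi_3\circ\nu)\ge\frac{3\kappa q}{4n^2}|B|^2$ where $\nu\notin\N$.

\emph{Step 3: gluing.} Let $\Psi(\nu)$ be the maximum of those $\Psi_j$ which are defined at $\nu$. By the choice of constants, $\Psi_1<\Psi_2$ on $\partial\mathcal T$, $\Psi_2<\Psi_3$ on $\partial W_\rho$, and $\Psi_3<\Psi$ on $\partial W_{\rho_0}$. Thus no $\Psi_j$ attains the maximum on the boundary of its own domain. Near any point, $\Psi$ is therefore the maximum of those $\Psi_j$ which attain it at that point. The function $\Psi$ vanishes on $\N$ and is positive elsewhere. A maximum of weak subsolutions is a weak subsolution, so \eqref{Lpsi} holds with the least of the three constants.
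\end{proof}

\section{Estimates for the Gauss map}

We now show that the Gauss image of a connected piece must shrink. Let $M$ be a connected branched minimal submanifold of $B_r=B_r(x)\subset\R^{n+m}$. Assume that $\Vol(M)\le\Lambda r^n$ and that $K=\overline{\gamma(M)}$ lies in an admissible set $\K$ and has diameter $d>0$. Fix an integer $N>2^{n+1}\Lambda/\omega_n$. Since $K$ is connected, Proposition \ref{many} provides $\delta$, $u_i$ and $P_i$.

Suppose that for every $i$ there is a point $p_i\in M\cap B_{r/2}$ with $|\gamma(p_i)-P_i|\le\delta d$. Lemma \ref{basic}(3), applied in $B_{r/2}(X(p_i))$, gives
$$\tfrac12\omega_n(r/2)^n\le\int_Mu_i\circ\gamma .$$
Since $\sum_iu_i\le1$, summation yields $2^{-n-1}N\omega_n\le\Lambda$, contrary to the choice of $N$. Hence
\begin{equation}\label{loss}
\text{there is }P\in K\text{ with }|P-\gamma(p)|>\delta d\ \text{ for all }p\in M\cap B_{r/2}.
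\end{equation}

Next let $M$ be a branched minimal submanifold of $B_R=B_R(x)$, not necessarily connected, with $\Vol(M)\le\Lambda R^n$ and $\gamma(M)\subset\K$. Let $M'$ be a component of $M\cap B_r$, where $r\le R$. Put $r_j=2^{-j}R$. As long as $r_j\ge r$, let $M_j$ be the component of $M\cap B_{r_j}$ containing $M'$, and set
$$K_j=\overline{\gamma(M_j)},\qquad d_j=\diam K_j .$$
The sets $K_j$ decrease. By Lemma \ref{basic}(2), $M_j$ is a branched minimal submanifold of $B_{r_j}$, and $\Vol(M_j)\le\Lambda r_j^n$ by the monotonicity formula. By \eqref{loss}, $K_j$ contains a point at distance at least $\delta d_j$ from $K_{j+1}$.

Suppose that $d_{j+J}>d_j/2$. The points just found in $K_j,\dots,K_{j+J-1}$ then have mutual distances at least $\delta d_j/2$. They lie in a ball of radius $d_j$ in $\Lambda^n\R^{n+m}$. Comparing volumes, we get
$$J\le(1+4/\delta)^{\binom{n+m}n}.$$
Fix an integer $J$ larger than the right side. Then $d_{j+J}\le d_j/2$ whenever $r_{j+J}\ge r$. If $l$ is the largest integer with $r_{lJ}\ge r$, it follows that
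$$\diam\gamma(M')\le2^{-l}\diam\gamma(M),\qquad 2^{-l}<2(r/R)^{1/J}.$$
With $\alpha=1/J$ we arrive at our main estimate.

\begin{thm}\label{holder}
Let $\K\subset\G$ be admissible and let $\Lambda>0$. There is $\alpha=\alpha(n,m,\K,\Lambda)\in(0,1)$ with the following property. Let $M$ be a branched minimal submanifold of $B_R(x)$ with $\Vol(M)\le\Lambda R^n$ and $\gamma(M)\subset\K$. Then for $0<r\le R$, every component $M'$ of $M\cap B_r(x)$ satisfies
$$\diam\gamma(M')\le2\Big(\frac rR\Big)^\alpha\diam\gamma(M).$$
\end{thm}

For hypersurfaces, stability supplies the restriction on the Gauss image. Let $M$ be a stable branched minimal hypersurface of $B_2$. Take $\N$, $\Psi$ and $c$ from Proposition \ref{psi}, and write $\Psi$ also for $\Psi\circ\nu$. For $0<k\le c/2$ put $\psi=(\Psi-k)_+$. If $\phi$ is Lipschitz with compact support in $M$, then \eqref{stab} and \eqref{Lpsi} give
\begin{align*}
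\int_M|B|^2\psi^2\phi^2&\le\int_M\n\Psi\cdot\n(\psi\phi^2)+\int_M\psi^2|\n\phi|^2\\
&\le\int_M(\Psi-c)|B|^2\psi\phi^2+\int_M\psi^2|\n\phi|^2 .
\end{align*}
Since $\Psi=\psi+k$ where $\psi>0$, we obtain
\begin{equation}\label{cacc}
\frac c2\int_M|B|^2(\Psi-k)_+\phi^2\le\int_M(\Psi-k)_+^2|\n\phi|^2 .
\end{equation}
Replacing $\phi$ by $\chi_j\phi$ and using Lemma \ref{basic}(1), we see that \eqref{cacc} holds for all $\phi\in C_c^\infty(B_2)$.

Fix $0<k\le c/4$ and put
$$k_j=(2-2^{-j})k,\qquad k_j'=\tfrac12(k_j+k_{j+1}),\qquad \rho_j=1+2^{-j},$$
$$a_j=\Vol\big(\{\Psi>k_j\}\cap B_{\rho_j}\big).$$
Below, $C$ depends only on $n$, $\N$ and $k$. Choose $\phi_j\in C_c^\infty(B_{\rho_j})$ with $0\le\phi_j\le1$, $\phi_j=1$ on $B_{\rho_{j+1}}$ and $|\n\phi_j|\le C2^j$. Inequality \eqref{cacc} at the level $k_j$ gives
$$\int_{\{\Psi>k_j'\}}|B|^2\phi_j^2\le C8^ja_j .$$
Let $\zeta_j=\min\{1,(\Psi-k_j')_+/(k_{j+1}-k_j')\}$. It vanishes where $\Psi\le k_j'$, and $|\n\zeta_j|\le C2^j|B|$ because $\Psi$ is Lipschitz away from $\N$. The Michael-Simon inequality \cite{ms} applies to $\zeta_j\phi_j$, again by Lemma \ref{basic}(1). Together with the Cauchy-Schwarz inequality it yields
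$$a_{j+1}^{(n-1)/n}\le C\int_M|\n(\zeta_j\phi_j)|\le C6^ja_j .$$
If $a_0$ is small enough, induction shows that $a_j\le6^{-nj}a_0$. Hence $\Psi\le2k$ on $M\cap B_1$.

Given $\sigma>0$, choose $k$ so small that $\Psi\le2k$ implies $\dist(\nu,\N)\le\sigma$. Since $a_0\le C\int_M\dist(\nu,\N)^2$, we have the following result.

\begin{thm}\label{tilt}
Let $\N=-\N$ be a nonempty finite subset of a great two-sphere in $S^n$, and let $\sigma>0$. There is $\ep=\ep(n,\N,\sigma)>0$ such that every stable branched minimal hypersurface $M$ of $B_2$ with $\int_M\dist(\nu,\N)^2\le\ep$ satisfies
$$\dist(\nu,\N)\le\sigma\qquad\text{on }M\cap B_1 .$$
\end{thm}

\section{Regularity theorems and related results}

Let $P_0=\R^n\times\{0\}$, write points of $\R^{n+m}$ as $(x,y)$, and let $\pi(x,y)=x$. A plane with $w>0$ is the graph of a linear map $Z$, and $v=\det(I+Z^TZ)^{1/2}$. Theorem \ref{holder} gives the following regularity theorem in every codimension.

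\begin{thm}\label{graph}
Let $M$ be a branched minimal submanifold of $D_2\times\R^m$ with bounded image. Suppose that $w>0$ and $v\le\beta<3$ on $M$. Then over $D_1$ the varifold of $M$ is the graph of a $Q$-valued $C^{1,\alpha}$ function, for some $Q\ge0$, of norm at most
$$C\sup_M\big(|y|+|Z|\big).$$
Here $\alpha\in(0,1)$ and $C$ depend only on $n,m,\beta$ and $Q$.
\end{thm}

\begin{proof}
The set $\Sigma=\pi(S\cap\overline{X(M)})$ is closed in $D_2$, and $\Ha^{n-1}(\Sigma)=0$. So almost every ray from a point of $D_2\setminus\Sigma$ misses $\Sigma$, and $D_2\setminus\Sigma$ is connected. The map $\pi\circ X$ is a local diffeomorphism, and it is proper over $D_2\setminus\Sigma$. It is therefore a covering there, of some finite degree $Q$. The preimage of $\Sigma$ has measure zero, so $\Vol(M)\le\beta Q\,2^n\omega_n$.

For $x\in D_1\setminus\Sigma$, let $p_1,\dots,p_Q$ be the points over $x$, and let $\mathcal J(x)$ be the unordered tuple of the pairs $(y(p_i),Z(p_i))$. Then $\mathcal J$ is continuous on $D_1\setminus\Sigma$.

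Suppose that a segment $[x,x']\subset D_1$ misses $\Sigma$. Its $Q$ lifts match the points over $x$ with the points over $x'$. The lift starting at $p_i$ has length less than $r=3|x'-x|$, so it lies in one component of $M\cap B_r(X(p_i))$. If $r\le1$, apply Theorem \ref{holder} in $B_1(X(p_i))$ with $\K=\K_\beta$. The coordinate $Z$ is bi-Lipschitz on $\K_\beta$, so along the lift
$$|Z-Z(p_i)|\le C|x'-x|^\alpha\sup_M|Z| .$$
If $r>1$ this inequality is trivial. Integrating $dy=Z\,dx$ along the lift, we obtain \eqref{jet} with $L=C\sup_M|Z|$.

Such pairs $(x,x')$ are dense. By continuity, \eqref{jet} holds for all $x,x'\in D_1\setminus\Sigma$. Hence $\mathcal J$ is uniformly continuous and extends to $D_1$, and the extension satisfies \eqref{jet}. By the area formula its graph is the varifold of $M$ over $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $y=x_{n+1}$ and $\tau=|\n y|$. Stationarity, tested with the field $\phi^2y\,e_{n+1}$, gives $\int\phi^2\tau^2\le4\int y^2|\n\phi|^2$. Thus
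$$\int_{M\cap B_8}\tau^2\le C(n)E^2 .$$
Take $\N=\{\pm e_{n+1}\}$, so that $\tau^2\le\dist(\nu,\N)^2\le2\tau^2$. If $\ep_0(n)$ is small, Theorem \ref{tilt} shows after a dilation that $\tau\le\frac12$ on $M\cap B_4$. On this set Bochner's formula gives
$$\tfrac12\Delta\tau^2\ge(1-2\tau^2)|B|^2\ge0 .$$
The function $y^2$ is also subharmonic. By Lemma \ref{basic}(3),
$$|y|+\tau\le C(n)E\qquad\text{on }M\cap B_3 .$$

Decrease $\ep_0$ so that $|y|\le\frac12$ there. Then $M\cap(D_2\times(-1,1))$ is a branched minimal hypersurface of $D_2\times\R$ with bounded image. On each of its components $\nu_{n+1}$ has a fixed sign, so we may orient the components to have $w>0$. Then $v\le2/\sqrt3<2$ and $|Z|\le2\tau$. Theorem \ref{graph} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $V$ be the limit of the varifolds of stable branched minimal hypersurfaces $M_j$; the sequence may be constant. By Allard's compactness theorem \cite{al}, $V$ and its tangent cones are stationary integral varifolds.

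We may assume that $x=0$ and that the given tangent cone is $\mathbf C=\mathbf C_0\times\R^{n-2}$ with $\mathbf C_0\subset\R^3$. The link of $\mathbf C_0$ is a stationary integral one-dimensional varifold in $S^2$. By Allard-Almgren \cite{aa} it consists of finitely many geodesic arcs. Hence there is a finite set $\N=-\N\subset S^2$ such that the function
$$\Phi(X,\nu)=\dist(\nu,\N)^2+\lan X,\nu\ran^2$$
vanishes $\mathbf C$-almost everywhere. It is continuous and even in $\nu$, so it can be integrated against varifolds.

Let $\Lambda=\|\mathbf C\|(B_{10})+1$. Fix small numbers $\sigma>0$ and then $\ep>0$, to be specified below. Replace $V$ and all the $M_j$ by their images under one fixed dilation which brings $V$ close to $\mathbf C$. For all large $j$ we then have
$$\Vol(M_j\cap B_8)\le\Lambda,\qquad\int_{M_j\cap B_8}\Phi\le\ep .$$
Take $\sigma$ so small that the closed $\sigma$-balls about the points of $\N$ are disjoint. Take $\ep$ so small that Theorem \ref{tilt} gives $\dist(\nu,\N)\le\sigma$ on $M_j\cap B_4$. Then $M_j\cap B_4$ is the disjoint union of the sets
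$$M_j^a=\{p\in M_j\cap B_4:|\nu(p)-a|\le\sigma\},\qquad a\in\N .$$
Each of them is a union of components. By Lemma \ref{basic}(2) it is a stable branched minimal hypersurface of $B_4$. Moreover
$$\int_{M_j^a}\lan X,a\ran^2\le2\ep+32\sigma^2\Lambda .$$

If $\sigma$ and $\ep$ are small enough, Theorem \ref{main1} applies to each $M_j^a$ after a rotation and a dilation by $5/2$. So in $B_{2/5}$ the varifold of $M_j^a$ is the graph of a multi-valued $C^{1,\alpha}$ function over $a^\perp$. The number of values is bounded in terms of $n$ and $\Lambda$. After passing to a subsequence, this number, the exponent and the bound for the norm are independent of $j$. By the compactness noted in Section 2, $V$ is in $B_{2/5}$ the sum of the limiting graphs. Each graph has a unique tangent cone at each of its points, and that cone is a sum of hyperplanes. The same therefore holds for $V$.

The points of $\spt V$ near which $V$ has no such description form a relatively closed set. At these points no tangent cone is invariant along an $(n-2)$-dimensional subspace. By Almgren's stratification theorem (see \cite{wh}) this set has Hausdorff dimension at most $n-3$. For $n=2$ the invariance condition is vacuous, so the set is empty.
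\end{proof}

\begin{rem}
The examples modeled on $\mathrm{Re}\,z^{1+1/Q}$ show that the exponent in Theorem \ref{main1} cannot exceed $1/Q$, so it must depend on $Q$. Our proof does not give its optimal value. We also make no assertion about the $\Ha^{n-2}$ measure of the branch set of a limit varifold in Theorem \ref{main2}.
\end{rem}

Theorem \ref{holder} can also be used at large scales. Any two points of a connected $M$ lie in one component of $M\cap B_r(0)$ for some $r$. Fixing this $r$ and letting $R\to\infty$ shows that the Gauss map is constant. This gives a Bernstein type theorem.

\begin{thm}\label{bern}
Let $M$ be a connected branched minimal submanifold of $\R^{n+m}$ with $\Vol(M\cap B_R(0))\le\Lambda R^n$ for all $R$. If its Gauss image lies in an admissible set, then $X(M)$ is contained in an affine $n$-plane.
\end{thm}

\begin{rem}
For smooth embedded hypersurfaces with Euclidean volume growth whose Gauss image omits a neighborhood of a half-equator, this was proved by Jost-Xin-Yang \cite[Theorem 6.5]{jxy1} assuming a Neumann-Poincar\'e inequality, and by Ding \cite{di} without that assumption. Theorem \ref{bern} applies to every compact set supporting a strictly convex function, in every codimension, and allows self-intersections and branch points.
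\end{rem}

\end{document}
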